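\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SU}{\operatorname{SU}}

\title{Bergman-Einstein metrics on strictly pseudoconvex Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
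\keywords{Bergman metric, K\"{a}hler-Einstein, Stein space, spherical CR structure}
\subjclass{Primary 32Q20, Secondary 32A25, 32T15}

\begin{document}

\begin{abstract}
It is shown that a normal Stein space of dimension $n\geq 2$ with compact, smooth, strictly pseudoconvex boundary has a
K\"{a}hler-Einstein Bergman metric if and only if it is the unit ball. This was conjectured by X. Huang and M. Xiao, and was known
for surfaces, for manifolds, and for finite quotients of the ball.

We continue the Bergman kernel meromorphically beyond the boundary. Its poles there lie on immersed complex hyperplanes, and the
Einstein equation forbids these to intersect themselves. We then prove that the only compact spherical CR manifold compatible with
this restriction is the sphere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

S. Y. Cheng conjectured in~\cite{Cheng} that the Bergman metric of a smoothly bounded strictly pseudoconvex domain in $\C^n$ is
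K\"{a}hler-Einstein only when the domain is biholomorphic to the ball $\B^n$. In other words, only on the ball is it a multiple of
the metric of Cheng and S.-T. Yau~\cite{ChengYau}. This was proved for $n=2$ by S. Fu and B. Wong~\cite{FuWong} and by S. Nemirovski and
R. Shafikov~\cite{NemSha}, and for all $n$ by X. Huang and M. Xiao~\cite{HuaXia1}. A strictly pseudoconvex domain in an arbitrary
complex manifold may contain compact subvarieties, and contracting them gives a normal Stein space with isolated singularities.
Huang and Xiao conjectured~\cite{HuaXia1,HuaXia2} that Cheng's statement remains true for these spaces. This article proves their conjecture.

\begin{thm}\label{thm:main}
Let $\Omega$ be a connected normal Stein space of dimension $n\geq 2$ with compact, smooth, strictly pseudoconvex boundary.
Then the Bergman metric on the regular part of $\Omega$ is K\"{a}hler-Einstein if and only if $\Omega$ is biholomorphic to $\B^n$.
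\end{thm}

X. Huang and X. Li~\cite{HuaLi} showed that the Einstein condition makes $\partial\Omega$ spherical, and obtained the theorem when $\Omega$ is
smooth. We use the first of these results as our starting point. P. Ebenfelt, M. Xiao and H. Xu~\cite{EbeXiaXu} treated the quotients
$\B^n/\Gamma$ with $\Gamma$ finite abelian, and S. Ganguly and S. Sinha~\cite{GanSin} settled the case $n=2$. Most recently Ganguly and
S. Sahi~\cite{GanSah} treated all finite fixed point free groups $\Gamma$, and deduced the conjecture when the boundary has a real algebraic
realization. But there are many other spherical boundaries, such as circle bundles over abelian varieties and over compact ball quotients.
In general one has no formula for the Bergman kernel.

Our setting is that of the work of C. van Coevering~\cite{vanCo} on K\"{a}hler-Einstein metrics on strictly pseudoconvex domains. There the analysis is done on a
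resolution of $\Omega$, the CR automorphisms of the boundary are extended to $\Omega$ in order to identify it, and the Einstein condition is used to exclude
singularities. A spherical boundary need not have automorphisms. We extend instead the CR immersions into $\partial\Omega$ of
\emph{caps}, the images of a hemisphere of $\partial\B^n$ under $\Aut(\B^n)$. The main step is the following.

\begin{thm}\label{thm:inj}
Let $\Omega$ be as in Theorem~\ref{thm:main}, with K\"{a}hler-Einstein Bergman metric. Then every CR immersion of a cap into
$\partial\Omega$ is injective on each complex hyperplane section of $\partial\B^n$ contained in the cap.
\end{thm}

To prove this we continue the Bergman kernel in one variable to points $z$ outside the ball. It acquires a pole along the image in $\Omega$ of the
hyperplane polar to $z$. Where two sheets of this image meet, the singular part of the kernel is an explicit rational function, and we show that it is
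incompatible with the Einstein equation. Theorem~\ref{thm:main} then follows from a result on spherical CR manifolds, Theorem~\ref{thm:sphere}.

Several of the tools are classical. Comparing the Bergman projection with a Cauchy-Fantappi\`{e} kernel is the method of N. Kerzman and
E. Stein~\cite{KerSte} and E. Ligocka~\cite{Lig}. The homogeneous form of the Monge-Amp\`{e}re equation is C. Fefferman's~\cite{Feff}. Enlarging a ball
until a developing map fails to extend, and then using recurrence, goes back to D. Fried~\cite{Fried}; see also~\cite{KulPin}.

By~\cite[Theorem 1.1]{vanCo} a strictly pseudoconvex domain $M$ in a complex manifold has a complete K\"{a}hler-Einstein metric of negative scalar curvature
exactly when $\mathbf{K}_M$ is positive. We obtain Cheng's conjecture for all of these metrics.

\begin{cor}\label{cor:main}
Let $M$ be a connected, relatively compact, smoothly bounded, strictly pseudoconvex domain in a complex manifold of dimension $n\geq2$.
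If its Bergman metric is defined and Einstein on some non-empty open set, then the Remmert reduction of $M$ is $\B^n$.
In particular, if $\mathbf{K}_M$ is positive, the complete K\"{a}hler-Einstein metric is a multiple of the Bergman metric only when $M\cong\B^n$.
\end{cor}

\section{Background}

Throughout $n\geq 2$ and $m=n+1$.

\begin{defn}
A Stein space $\Omega$ has \emph{compact, smooth, strictly pseudoconvex boundary} if it is a relatively compact open subset of a complex space $\Omega'$,
and $S=\partial\Omega$ is a smooth strictly pseudoconvex hypersurface in the regular part of $\Omega'$.
\end{defn}

We always assume that $\Omega$ is connected and normal. Its singular set is compact and analytic, hence finite, and we write
$\Omega^\circ=\Omega\setminus\Sing\Omega$. After shrinking $\Omega'$, we may assume that it is a closed analytic subset of some $\C^d$~\cite{Nar},
and that $\Omega=\{\rho<0\}$ for a continuous plurisubharmonic function $\rho$ on $\Omega'$ which is smooth and strictly plurisubharmonic near $S$.
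Let $M'\rightarrow\Omega'$ be a resolution which is an isomorphism over the regular part, and let $M$ be the preimage of $\Omega$.

The inner product $(\sigma,\tau)=2^{-n}i^{n^2}\int\sigma\wedge\bar{\tau}$ of $(n,0)$-forms does not depend on a metric. Let $\cH$ be the space of
square integrable holomorphic $n$-forms on $\Omega^\circ$. These extend holomorphically to $M$. We denote by $P$ the orthogonal projection onto $\cH$.
If $\{\sigma_j\}$ is an orthonormal basis of $\cH$, the \emph{Bergman kernel} is $K(p,q)=\sum_j\sigma_j(p)\otimes\overline{\sigma_j(q)}$.
If $\kappa(y,z)$ is its coefficient in a coordinate chart, the \emph{Bergman metric} is $g_{j\bar{k}}=\partial_j\partial_{\bar{k}}\log\kappa(y,y)$.
For the ball the kernel is
\begin{equation}
K_0(y,z)=c_n\bigl(1-\langle y,z\rangle\bigr)^{-m},\qquad c_n=\frac{n!}{\pi^n},\quad \langle y,z\rangle=\sum_j y_j\bar{z}_j,
\end{equation}
and the Bergman metric is Einstein. So only one direction of Theorem~\ref{thm:main} requires proof.

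Write $\B=\B^n$ and $\Sph=\partial\B$. A CR manifold is \emph{spherical} if it is locally CR diffeomorphic to $\Sph$. By a \emph{CR immersion} we mean a
smooth local CR diffeomorphism. We will use the following two theorems.

\begin{thm}[\cite{HuaLi}]\label{thm:HL}
If the Bergman metric on $\Omega^\circ$ is K\"{a}hler-Einstein, then $S$ is spherical.
\end{thm}

\begin{thm}[Kohn, {\cite[Ch.~III]{FolKoh}}]\label{thm:Kohn}
For any Hermitian metric on $M'$, the maximal closed operator $\db:L^2_{n,0}(M)\rightarrow L^2_{n,1}(M)$ has closed range.
\end{thm}

For $c<1$ put
\begin{equation}
D_c=\{y\in\Sph:\re y_1>c\},\qquad B_c=\{y\in\B:\re y_1>c\}.
\end{equation}

\begin{defn}
A \emph{cap} is the image of the hemisphere $D_0$ under an element of $\Aut(\B)$. Its \emph{vertices} are the images of $(\pm i,0,\ldots,0)$.
A \emph{hyperplane section} is a set $Q\cap\Sph$, where $Q$ is a complex hyperplane meeting $\B$.
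\end{defn}

Every automorphism of the disk in the variable $y_1$ lifts to $\B$. Using these lifts and $\operatorname{U}(n-1)$, one sees that the stabilizer of a cap is transitive
on the boundary points other than the vertices. One also sees that a compact subset of a cap lies in a second cap whose closure is contained in the first.
Finally, we recall three standard facts.
\begin{itemize}
\item[(S1)] A CR immersion of a connected open subset of $\Sph$ into $\Sph$ is the restriction of an element of $\Aut(\B)$~\cite{Alex}.
Hence two CR immersions of a connected open subset of $\Sph$ into a spherical CR manifold coincide if they do so near one point.
\item[(S2)] A smooth CR function on $D_c$ has a unique extension which is holomorphic on $B_c$ and smooth on $B_c\cup D_c$~\cite[Ch.~18]{Rud}.
\item[(S3)] A sequence in $\Aut(\B)$ has a subsequence which either converges in $\Aut(\B)$, or converges to a constant $\beta\in\Sph$ locally uniformly on
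$\Sph\setminus\{\alpha\}$ for some $\alpha\in\Sph$. This is immediate from the Cartan decomposition of $\SU(1,n)$.
\end{itemize}

\section{The Bergman kernel beyond the boundary}

The Einstein condition is not used in this section.

\subsection{Extension of CR immersions}

The first half of the following proof is the argument used for CR automorphisms in~\cite[\S 4.1]{vanCo}.

\begin{lem}\label{lem:ext}
A CR immersion $F:D_c\rightarrow S$ extends to a smooth map $F:B_c\cup D_c\rightarrow\overline{\Omega}$ which maps $B_c$ holomorphically into $\Omega$.
It is a local diffeomorphism outside $E=F^{-1}(\Sing\Omega)$. For each $c'>c$ the set $E\cap B_{c'}$ is finite, and the number of points in the fibers of
$F|_{\overline{B}_{c'}}$ is bounded.
\end{lem}

\begin{proof}
By (S2) $F$ extends as a map into $\C^d$. If an entire function $h$ vanishes on $\Omega'$, then $h\circ F$ vanishes on $D_c$ and so on $B_c$.
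Thus $F$ maps into $\Omega'$. On each slice $\B\cap\{y_1=a\}$, $\re a>c$, the function $\rho\circ F$ is plurisubharmonic with boundary value zero.
If it vanished at an interior point, the slice would be mapped into $S$. Since $\rho$ is strictly plurisubharmonic there, $F$ would be constant on the slice.
This is impossible because $F$ is an immersion on its boundary. Therefore $F(B_c)\subset\Omega$.

At a point of $D_c$ the differential of $F$ is complex linear and injective on a real hyperplane, so it is invertible.
Let $E'\subset B_c$ be the analytic set of points which are mapped to $\Sing\Omega$ or at which $dF$ has rank less than $n$.
It does not accumulate on $D_c$, so $E'\cap\{\re y_1\geq c'\}$ is compact for every $c'>c$. Thus $\re y_1$ attains a maximum on each irreducible component of $E'$.
It is then constant on the component, which is therefore compact and is a point. So $E'$ is discrete. The zero set of a Jacobian is empty or a hypersurface,
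so $E'=E$. The fibers of $F$ are now discrete, $F$ is a finite map near each point of $E$, and the last assertion follows by compactness.
\end{proof}

\subsection{A local reproducing formula}

For the rest of this section fix $\epsilon>0$ and a CR immersion $F:D_{-2\epsilon}\rightarrow S$, extended as in Lemma~\ref{lem:ext}.
Let $\chi$ be a smooth function on $\overline{\B}$, depending only on $\re y_1$, with $\chi=1$ for $\re y_1\geq0$ and $\chi=0$ for $\re y_1\leq-\epsilon$.
We choose it so that $\supp d\chi$ is contained in $\{-\epsilon<\re y_1<0\}$ and is disjoint from $E$.

For $z\in\C^n$ let $Q_z=\{y:\langle y,z\rangle=1\}$, and set
\begin{equation}
\cU=\bigl\{z\in\C^n:\ \re z_1>0,\ \ Q_z\cap\overline{\B}\subset\{\re y_1>0\}\bigr\}.
\end{equation}
This is an open set containing $B_0$. It is connected, because $z\in\cU$ implies $tz\in\cU$ for $0<t\leq1$.
Every hyperplane section contained in $D_0$ is of the form $Q_z\cap\Sph$ with $z\in\cU$. Indeed, the convex hull $Q\cap\overline{\B}$ of the section lies in
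$\{\re y_1>0\}$, so $0\notin Q$ and $Q=Q_z$ for some $z$. And $\re z_1>0$ because $z/|z|^2\in Q\cap\B$.

For $z\in\cU$ define
\begin{equation}
e(z,y)=\frac{c_n\,(|y_1|^2-1)}{n\,(y_1-z_1)(1-\langle z,y\rangle)^n}\,\frac{\partial\chi}{\partial\bar{y}_1}(y).
\end{equation}
The denominator does not vanish on $\supp d\chi$. So $e$ is smooth on $\cU\times\overline{\B}$ and holomorphic in $z$.

\begin{lem}\label{lem:reprod}
If $f$ is holomorphic and square integrable on $B_{-\epsilon}$ and $z\in B_0$, then
\begin{equation}\label{eq:reprod}
f(z)=\int_{B_{-\epsilon}}f(y)\bigl(\chi(y)K_0(z,y)+e(z,y)\bigr)\,dV(y).
\end{equation}
\end{lem}

\begin{proof}
Since $B_{-\epsilon}$ is bounded and convex, polynomials are dense in its Bergman space, and we may assume that $f$ is a polynomial.
On $\overline{\B}\cap\{y_1\neq z_1\}$ put
\[ V_j=\frac{c_n\,(y_1\bar{y}_j-\delta_{1j})}{n\,(y_1-z_1)(1-\langle z,y\rangle)^n}. \]
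Differentiation gives $\sum_j\partial V_j/\partial\bar{y}_j=K_0(z,y)$, and $\sum_jV_jy_j=0$ on $\Sph$. As $y_1\neq z_1$ on the support of $1-\chi$,
we may integrate by parts, and there is no boundary term:
\[ \int_{\B}(1-\chi)f\,K_0(z,\cdot)\,dV=\int_{\B}f\,V_1\frac{\partial\chi}{\partial\bar{y}_1}\,dV=\int_{\B}f\,e(z,\cdot)\,dV. \]
Now (\ref{eq:reprod}) follows from the reproducing property of $K_0$.
\end{proof}

\subsection{The continuation}

Let $dy=dy_1\wedge\cdots\wedge dy_n$. For $\sigma\in\cH$ write $F^*\sigma=\sigma^F dy$. The function $\sigma^F$ extends holomorphically over the
discrete set $E$, and it is square integrable on $B_{-\epsilon}$ by Lemma~\ref{lem:ext}. For $z\in B_0$ define $k_z\in\cH$ by
\[ (\sigma,k_z)=\sigma^F(z),\qquad\sigma\in\cH. \]
For $z\notin E$, the form $k_z(q)$ is $K(q,F(z))$ with the second variable written in the coordinate $z$.
We denote by $\cU^*$ the set $\cU$ with the conjugate complex structure.

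\begin{prop}\label{prop:cont}
The form $k_z(q)$ extends meromorphically to $(q,z)\in\Omega^\circ\times\cU^*$. Let $(q^0,z^0)$ be a point of this manifold, and let $G_1,\ldots,G_N$ be the
local inverses of $F$ which send $q^0$ to the points of $F^{-1}(q^0)\cap Q_{z^0}$. Then
\begin{equation}\label{eq:polar}
k_z-\sum_{i=1}^N G_i^*\bigl(K_0(\cdot,z)\,dy\bigr)
\end{equation}
is holomorphic near $(q^0,z^0)$.
\end{prop}

\begin{proof}
For a form $\alpha$ supported in $\overline{B}_{-\epsilon}$, let $F_*\alpha$ be the form on $\Omega^\circ$ obtained by summing over the local inverses of $F$.
By Lemma~\ref{lem:ext} the sum is locally finite and $F_*$ commutes with $\db$. On $(n,0)$-forms $F_*$ is bounded in $L^2$ and is adjoint to $F^*$.
For $z\in\cU$ put
\[ a_z=F_*\bigl(\chi K_0(\cdot,z)\,dy\bigr),\quad b_z=F_*\bigl(\overline{e(z,\cdot)}\,dy\bigr),\quad f_z=F_*\bigl(\db\chi\wedge K_0(\cdot,z)\,dy\bigr). \]
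The form $a_z$ is defined away from $F(Q_z\cap\overline{\B})$. The forms $b_z$ and $f_z$ involve only the compact set $\supp d\chi$, which misses $E$ and $Q_z$.
So $z\mapsto b_z$ and $z\mapsto f_z$ are holomorphic maps from $\cU^*$ to $L^2_{n,0}(M)$ and $L^2_{n,1}(M)$.

Suppose first that $z\in B_0$. Then $a_z$ is square integrable, and Lemma~\ref{lem:reprod} says that
\begin{equation}\label{eq:proj}
k_z=P(a_z+b_z).
\end{equation}
Near the exceptional set of $M$ the form $a_z$ is holomorphic and square integrable, so it extends over this set. Hence $\db a_z=f_z$ on $M$.
By Theorem~\ref{thm:Kohn} the range $\mathcal{R}$ of $\db$ is closed, and $\db$ has a bounded inverse $T:\mathcal{R}\rightarrow\cH^\perp$.
Thus $Pa_z=a_z-Tf_z$, and (\ref{eq:proj}) becomes
\begin{equation}\label{eq:k}
k_z=a_z+r_z,\qquad r_z=Pb_z-Tf_z.
\end{equation}

Since $\mathcal{R}$ is closed and $\cU$ is connected, the identity theorem gives $f_z\in\mathcal{R}$ for all $z\in\cU$. So $r_z$ is a holomorphic map from
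$\cU^*$ to $L^2_{n,0}(M)$ with $\db r_z=-f_z$. We define $k_z$ for all $z\in\cU$ by (\ref{eq:k}).

We have $\chi=1$ near the points $G_1(q^0),\ldots,G_N(q^0)$. Let $G_i$, $i>N$, be the local inverses at the remaining points of $F^{-1}(q^0)\cap\supp\chi$.
On a small neighborhood $V$ of $q^0$ the form (\ref{eq:polar}) equals
\[ r_z+\sum_{i>N}G_i^*\bigl(\chi K_0(\cdot,z)\,dy\bigr). \]
For $z$ near $z^0$ this is $\db$-closed on $V$, and it depends holomorphically on $z\in\cU^*$ as an element of $L^2_{n,0}(V)$. It is therefore holomorphic in $(q,z)$.
\end{proof}

\section{The Einstein equation}

\subsection{Homogeneous coordinates}

Let $Y=(Y_0,\ldots,Y_n)$ be a column vector and $W=(W_0,\ldots,W_n)$ a row vector. A meromorphic function $\kappa(y,z)$ of $y$ and $\bar{z}$ determines a function
$\Phi(Y,W)$, homogeneous of degree $-m$ in each variable, by
\[ \Phi(Y,W)=c_n^{-1}\kappa(y,z)\quad\text{for}\quad Y=(1,y),\ W=(1,-\bar{z}). \]
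We represent elements of $\Aut(\B)$ by matrices $\gamma\in\SU(1,n)$. The Jacobian of $\gamma$ at $y$ is $(\gamma Y)_0^{-m}$, so
\begin{equation}\label{eq:hom}
\kappa(y,z)=K_0(\gamma y,z)\det\gamma'(y)\quad\text{corresponds to}\quad\Phi=(W\gamma Y)^{-m}.
\end{equation}
Define
\begin{equation}
\cJ[\Phi]=\det\left(\frac{\partial^2U}{\partial Y_j\,\partial W_k}\right)_{0\leq j,k\leq n},\qquad U=\Phi^{-1/m}.
\end{equation}
This does not depend on the branch of $U$, and it is meromorphic. It is invariant under the substitution $Y\mapsto gY$, $W\mapsto Wg^{-1}$.
Euler's relations reduce it to a bordered determinant, which gives
\begin{equation}\label{eq:J}
\cJ[\Phi]=\frac{c_n}{m^n\kappa}\det\left(\frac{\partial^2\log\kappa}{\partial y_j\,\partial\bar{z}_k}\right).
\end{equation}
Therefore the equation $\Ric_g=-\lambda g$, once polarized, takes the following form.

\begin{defn}
We say that $\Phi$ is \emph{Einstein} if $\cJ[\Phi]\not\equiv0$ and, for some constant $\lambda$ and all $j,k$,
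\begin{equation}\label{eq:Einstein}
\frac{\partial^2\log\cJ[\Phi]}{\partial Y_j\,\partial W_k}=(\lambda-1)\frac{\partial^2\log\Phi}{\partial Y_j\,\partial W_k}.
\end{equation}
\end{defn}

By (\ref{eq:J}), when $\kappa$ is the coefficient of a form of top degree in each variable, this condition is unaffected by a holomorphic change of
coordinates in either variable.

\subsection{A single pole}

Let $x=WY$ and $\Box=\sum_j\partial^2/\partial Y_j\partial W_j$. The hypersurface $\Pi=\{x=0\}$ is smooth where $Y,W\neq0$.

\begin{lem}\label{lem:one}
Suppose that $\Phi=x^{-m}+H$ is Einstein, with $H$ holomorphic near a point of $\Pi$. Then $\cJ[\Phi]\equiv1$, and $\Box H=0$ on $\Pi$.
\end{lem}

\begin{proof}
We write $O(x^k)$ for a holomorphic function divisible by $x^k$. We have
\[ U=x(1+x^mH)^{-1/m}=x-\tfrac{1}{m}x^{m+1}H+O(x^{2m+1}). \]
So the matrix of second derivatives of $U$ is $I+A$, where $A=x^{m-1}R+O(x^m)$ and $R$ has rank at most one. The minors of $A$ of order two or more are
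$O(x^{2m-1})$, and hence $\det(I+A)=1+\tr A+O(x^{2m-1})$. Since $\Box x^{m+1}=2m(m+1)x^m$ and $H$ has degree $-m$ in each variable,
Euler's relations give $\Box(x^{m+1}H)=x^{m+1}\Box H$. Thus
\begin{equation}\label{eq:expand}
\cJ[\Phi]=1-\tfrac{1}{m}x^{m+1}\Box H+O(x^{2m-1}).
\end{equation}

In particular the left side of (\ref{eq:Einstein}) is holomorphic. The right side has a pole on $\Pi$ unless $\lambda=1$. So $\lambda=1$, and
$\log\cJ[\Phi]=u(Y)+v(W)$ locally. This function vanishes on $\Pi$, so $du(Y)$ is proportional to $W$ whenever $WY=0$. As $n\geq2$, this forces $du=0$,
and likewise $dv=0$. Therefore $\cJ[\Phi]\equiv1$. The last assertion follows from (\ref{eq:expand}), because $2m-1>m+1$.
\end{proof}

\subsection{Intersecting poles}

We call $\gamma\in\Aut(\B)$ a \emph{point reflection} if it is conjugate to $y\mapsto e^{i\theta}y$ with $e^{i\theta}\neq1$.

\begin{prop}\label{prop:two}
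Let $\gamma_1=I,\ \gamma_2=\gamma,\ \gamma_3,\ldots,\gamma_N$, $N\geq2$, be distinct elements of $\Aut(\B)$, and put $x_i=W\gamma_iY$.
Suppose that $x_1=x_2=0$ at $(Y^0,W^0)$, where $W^0\neq0$ and $Y^0,\gamma Y^0$ are linearly independent. Assume that either
\begin{itemize}
\item[(i)] the minimal polynomial of $\gamma$ has degree at least three, or
\item[(ii)] $\gamma$ is a point reflection.
\end{itemize}
If $h$ is holomorphic near $(Y^0,W^0)$, then $\Phi=\sum_{i=1}^Nx_i^{-m}+h$ is not Einstein.
\end{prop}

\begin{proof}
Suppose that it is. The $x_i$ are pairwise non-proportional irreducible polynomials, so Lemma~\ref{lem:one} applies at a generic point of $\Pi=\{x_1=0\}$.
Hence, near $(Y^0,W^0)$,
\begin{equation}\label{eq:conseq}
\cJ[\Phi]\equiv1,\qquad \Box\Bigl(\sum_{i\geq2}x_i^{-m}+h\Bigr)=0\ \text{ on }\Pi.
\end{equation}
Near $(Y^0,W^0)$ the set $C=\{x_1=x_2=0\}$ is a connected manifold of codimension two. A bilinear form $WAY$ vanishes on it if and only if $AY$ lies in the span of
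$Y$ and $\gamma Y$ for all $Y$ near $Y^0$. This is equivalent to
\begin{equation}\label{eq:span}
Y\wedge\gamma Y\wedge AY=0\quad\text{for all }Y\in\C^m.
\end{equation}

\emph{Case} (i). Here $\gamma-\mu I$ has rank at least two for every $\mu$, so the eigenvectors of $\gamma$ form a set of codimension at least two.
Outside this set (\ref{eq:span}) gives $AY=a(Y)Y+b(Y)\gamma Y$, with $a$ and $b$ holomorphic and homogeneous of degree zero. By Hartogs' theorem they are constant.
So (\ref{eq:span}) holds only for $A=aI+b\gamma$. In particular $W\gamma^2Y$ does not vanish identically on $C$.

Neither does $x_i$ for $i\geq3$. For if $\gamma_i=aI+b\gamma$, then taking adjoints for the Hermitian form of signature $(1,n)$ gives
\[ (|a|^2+|b|^2-1)I+\bar{a}b\,\gamma+a\bar{b}\,\gamma^{-1}=0. \]
By (i) we get $ab=0$, so $\gamma_i$ equals $\gamma_1$ or $\gamma_2$ in $\Aut(\B)$.

Choose a point of $C$ at which $W\gamma^2Y$ and $x_3,\ldots,x_N$ are non-zero. We have
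\[ \Box\,x_2^{-m}=m(m+1)\,x_2^{-m-2}\,W\gamma^2Y-m\,x_2^{-m-1}\tr\gamma. \]
This is unbounded on $\Pi$ near the chosen point, while the other terms in the second equation of (\ref{eq:conseq}) are bounded. This is a contradiction.

\emph{Case} (ii). After a conjugation, $\gamma$ is diagonal with eigenspaces $\C e_0$ and $e_0^\perp$, where $e_0=(1,0,\ldots,0)$.
Suppose that $x_i$ vanishes on $C$. By (\ref{eq:span}), $\gamma_i$ preserves the plane spanned by $e_0$ and $Y$ for generic $Y$, hence for all $Y$.
So it preserves $\C e_0$, and being unitary it preserves $e_0^\perp$, on which it is a scalar. Thus
\[ x_i=\lambda_iX+\mu_iZ,\qquad X=W_0Y_0,\quad Z=\sum_{j\geq1}W_jY_j,\quad|\lambda_i|=|\mu_i|=1. \]
Move to a point of $C$ where the remaining $x_i$ are non-zero, and absorb them into $h$. The functions $X,Z$ are part of a coordinate system there, and
\[ \Phi=\Phi_*+h,\qquad\Phi_*=Z^{-m}f(X/Z),\qquad f(t)=\sum_i(\lambda_it+\mu_i)^{-m}. \]
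The poles $t_i=-\mu_i/\lambda_i$ of $f$ are distinct points of the unit circle, there are at least two of them, and $t_1=-1$.

Put $t=X/Z$ and $G=f^{-1/m}$, so that $U_*=\Phi_*^{-1/m}=ZG(t)$. The matrix of second derivatives of $U_*$ is
\begin{equation}\label{eq:Hess}
\operatorname{diag}\bigl(G',G-tG',\ldots,G-tG'\bigr)+\frac{G''}{Z}\,\partial_Y(X-tZ)\otimes\partial_W(X-tZ),
\end{equation}
where $t$ is held constant in the last two derivatives. Its determinant is
\begin{equation}\label{eq:ODE}
\cJ[\Phi_*]=(G-tG')^{n-1}\bigl(GG'-tG'^2+tGG''\bigr),
\end{equation}
a rational function of $t$ alone.

Fix $t$ with $f(t)\neq0,\infty$ and let $Z\rightarrow0$. On a ball of radius comparable to $|Z|$ we have $|U-U_*|\leq \text{const}\,|Z|^{m+1}$.
By the Cauchy estimates the second derivatives of $U$ and $U_*$ differ by at most $\text{const}\,|Z|^{m-1}$. The second term of (\ref{eq:Hess}) has rank at most one, so all
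minors of (\ref{eq:Hess}) are bounded by $\text{const}\,|Z|^{-1}$. Therefore
\[ \bigl|\cJ[\Phi]-\cJ[\Phi_*]\bigr|\leq\text{const}\,|Z|^{m-2}\rightarrow0, \]
and (\ref{eq:ODE}) is identically $1$.

Suppose that $f$ has a zero at $\omega\neq0$. Then $G\sim c(t-\omega)^{\nu}$ with $\nu<0$. The two factors in parentheses in (\ref{eq:ODE}) are asymptotic to
$-c\nu\omega(t-\omega)^{\nu-1}$ and $-c^2\nu\omega(t-\omega)^{2\nu-2}$, so (\ref{eq:ODE}) is unbounded. Hence there is no such zero, and
\[ \psi(t):=(t-t_1)^mf(t)=c\,t^l\prod_{i\geq2}(t-t_i)^{-m} \]
for some $c\neq0$ and $l\geq0$. On the other hand, the definition of $f$ shows that $\psi-1$ vanishes at $t_1$ to order at least $m\geq3$. Thus
\[ 0=\Bigl(t\frac{d}{dt}\Bigr)^2\log\psi\,\Big|_{t=t_1}=m\sum_{i\geq2}\frac{t_1t_i}{(t_1-t_i)^2}=-m\sum_{i\geq2}\frac{1}{|t_1-t_i|^2}, \]
which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inj}}

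Let $F$ be a CR immersion of a cap into $S$, and let $Q\cap\Sph$ be a hyperplane section in the cap. After shrinking the cap and applying an automorphism, we may assume that
$F$ is defined on $D_{-2\epsilon}$ and that $Q\cap\Sph\subset D_0$. We use the notation of Section 3.

Suppose that $\eta^1\neq\eta^2$ are points of $Q\cap\Sph$ with the same image $p$. Let $\eta^1,\ldots,\eta^L$ be all the preimages of $p$ in $\supp\chi$.
They lie on $\Sph$. By (S1) and (S2) there are $\gamma_i\in\Aut(\B)$, with $\gamma_1=I$, such that
\begin{equation}\label{eq:deck}
\gamma_i\eta^1=\eta^i,\qquad F\circ\gamma_i=F\ \text{ near }\eta^1\text{ in }\overline{\B}.
\end{equation}
The $\gamma_i$ are distinct. Write $\gamma=\gamma_2$. Choose $y^0\in\B$ close to $\eta^1$, and a hyperplane close to $Q$ through $y^0$ and $\gamma y^0$.
It is $Q_{z^0}$ for some $z^0\in\cU$. By compactness, the preimages of $q^0=F(y^0)$ in $\supp\chi$ are among the points $\gamma_iy^0$.
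Number them so that those on $Q_{z^0}$ are $\gamma_1y^0,\ldots,\gamma_Ny^0$, where $N\geq2$.

Write $F^*k_z=\kappa(y,z)\,dy$ for $y$ near $y^0$. By Proposition~\ref{prop:cont} and (\ref{eq:hom}), near $(y^0,z^0)$ the function $\kappa$ corresponds to
\[ \Phi=\sum_{i=1}^N(W\gamma_iY)^{-m}+h \]
with $h$ holomorphic. For $z$ near $y^0$, $\kappa(y,z)$ is the Bergman kernel of $\Omega$ in the coordinate given by $F$, so it satisfies (\ref{eq:Einstein}) there.
This is an identity between meromorphic tensors on the connected manifold $\Omega^\circ\times\cU^*$. So $\Phi$ is Einstein near $(y^0,z^0)$.

We obtain a contradiction from Proposition~\ref{prop:two} once we check that $\gamma$ satisfies (i) or (ii). Suppose that its minimal polynomial has degree two.
Then the complex line through $y^0$ and $\gamma y^0$ is $\gamma$-invariant. It meets $\overline{\B}$ in a closed disk $\Delta\subset Q_{z^0}$, which lies in the domain of $F$.
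By (\ref{eq:deck}) and the identity theorem, $F\circ\gamma=F$ on a neighborhood of $\Delta$ in $\overline{\B}$. The map $\gamma$ has a fixed point $o\in\Delta$.
At $o$, and at any fixed point near $o$, the map $F$ is not locally injective. By Lemma~\ref{lem:ext} these points belong to the discrete set $E\subset\B$.
So $o$ is an isolated fixed point in $\B$. Hence $\gamma$ is diagonalizable with two eigenvalues, and the eigenspace corresponding to $o$ is a line.
That is, $\gamma$ is a point reflection. \qed

\section{Spherical CR boundaries}

In this section we prove the following, which makes no reference to a filling.

\begin{thm}\label{thm:sphere}
Let $S$ be a compact spherical CR manifold of dimension $2n-1\geq3$. Suppose that every CR immersion of a cap into $S$ is injective on each hyperplane section
contained in the cap. Then there is an injective CR immersion $\Sph\rightarrow S$.
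\end{thm}

\subsection{Extension across the boundary of a cap}

\begin{prop}\label{prop:across}
Let $S$ be as in Theorem~\ref{thm:sphere}, let $F:D\rightarrow S$ be a CR immersion of a cap, and let $\xi\in\partial D$ not be a vertex.
Then $F$ extends as a CR immersion to a neighborhood of $\xi$.
\end{prop}

We work in the Siegel domain $\{(\zeta,s)\in\C^{n-1}\times\C:\re s>|\zeta|^2\}$. The projective map $y=(1-s,2\zeta)/(1+s)$ identifies it with $\B$, and identifies
$\Sph$ with $\{\re s=|\zeta|^2\}\cup\{\infty\}$. The hemisphere $D_0$ becomes $\{|s|<1\}$. Let $\mathbf{e}=(1,0,\ldots,0)\in\C^{n-1}$.
Using the automorphism $(\zeta,s)\mapsto(\zeta-\mathbf{e},s-2\zeta_1+1)$ and the transitivity noted in Section 2, we may assume that
\begin{equation}
D=\{|1-2\zeta_1+s|<1\}\cap\Sph,\qquad\xi=(0,0).
\end{equation}
Let $\delta_r(\zeta,s)=(r\zeta,r^2s)$ be the dilations, and let $\mathbf{x}(r)=\delta_r(\mathbf{e},1)$ for $0<r<\infty$. With $\mathbf{x}(0)=\xi$ and
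$\mathbf{x}(\infty)=\infty$ this is an embedded arc in $\Sph$, and $\mathbf{x}(r)\in D$ for $0<r<2$. The set
\[ O=\{|\zeta_1-1|<\tfrac12,\ |s|<2\}\cap\Sph \]
is a neighborhood of $\mathbf{x}(1)$, and $\delta_rO\subset D$ for small $r$.

\begin{lem}\label{lem:avoid}
For each $r'\in(0,1)$ we have $F(\mathbf{x}(r'))\notin F(\delta_rO)$ for all sufficiently small $r$.
\end{lem}

\begin{proof}
It suffices to join $\mathbf{x}(r')$ to any point of $\delta_rO$ by a hyperplane section in $D$. The implied constants below depend only on $r'$.
The two points lie on a hyperplane $Q=\{\zeta_1=a+cs\}$ with
\[ c=c_0+O(r),\quad c_0=1/r'>1,\qquad\re a\geq r/3,\quad|a|\leq2r. \]
As $c\neq0$, the section $Q\cap\Sph$ does not contain $\infty$. On it $|a+cs|^2\leq\re s$, so $s$ is bounded and
\[ \re s\geq c_0^2|s|^2-O(r|s|). \]
Put $b=2c_0-1$ and $u=2\zeta_1-s=2a+(2c-1)s$. A point lies in $D$ when $2\re u>|u|^2$. On $Q\cap\Sph$ we have
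\[ 2\re u-|u|^2\geq\tfrac43r+b\,(2c_0^2-b)|s|^2-O(r^2+r|s|). \]
Since $b\,(2c_0^2-b)>0$, this is positive for small $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:across}]
We first show that $F(\mathbf{x}(r))$ converges as $r\rightarrow0$. Suppose not. Since $S$ is compact, the curve has a cluster point, and we take a CR chart
$\phi:V\rightarrow\phi(V)\subset\Sph$ about it. For arbitrarily small $r$ the curve crosses a fixed annulus in this chart. So there are
$r_k^1<r_k^2<r_k^3$, tending to zero, such that $F(\mathbf{x}(r))\in V$ for $r\in[r_k^1,r_k^3]$, and such that the points
$p_k^i=\phi(F(\mathbf{x}(r_k^i)))$ converge to three distinct points $p^1,p^2,p^3\in\phi(V)$.
By (S1), $\phi\circ F=g_k$ near $\mathbf{x}([r_k^1,r_k^3])$ for some $g_k\in\Aut(\B)$. Put $r_k=r_k^2$ and $h_k=\delta_{r_k}^{-1}\circ g_k^{-1}$. Then
\begin{equation}\label{eq:order}
h_k(p_k^1)\in\mathbf{x}([0,1]),\qquad h_k(p_k^2)=\mathbf{x}(1),\qquad h_k(p_k^3)\in\mathbf{x}([1,\infty]).
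\end{equation}

Pass to a subsequence as in (S3). We claim that there are an index $i$ and a ball $V'\subset\phi(V)$ about $p^i$ with $h_k(V')\subset O$ for all large $k$.
If $h_k$ converges in $\Aut(\B)$, take $i=2$. Otherwise $h_k\rightarrow\beta$ away from $\alpha$. If $\alpha\neq p^2$, then $\beta=\mathbf{x}(1)$ by (\ref{eq:order}).
If $\alpha=p^2$, then $\beta\in\mathbf{x}([0,1])\cap\mathbf{x}([1,\infty])$ by (\ref{eq:order}), and again $\beta=\mathbf{x}(1)$. So any $i$ with $p^i\neq\alpha$ will do.

For large $k$ the connected set $g_k^{-1}(V')\subset\delta_{r_k}O\subset D$ contains $\mathbf{x}(r_k^i)$. Near this point $F=\phi^{-1}\circ g_k$, so by (S1) this holds on
all of $g_k^{-1}(V')$. Therefore $\phi^{-1}(V')\subset F(\delta_{r_k}O)$ for all large $k$. But $\phi^{-1}(V')$ contains $F(\mathbf{x}(r_l^i))$ for some fixed $l$.
This contradicts Lemma~\ref{lem:avoid}.

So $F(\mathbf{x}(r))$ has a limit $p$. Let $\phi$ be a chart about $p$. By (S1) there is a single $g\in\Aut(\B)$ with $\phi\circ F=g$ near $\mathbf{x}((0,r_0])$ for some $r_0>0$,
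and $g(\xi)=\phi(p)$. Then $\phi^{-1}\circ g$ is defined on a neighborhood of $\xi$, which we choose to have connected intersection with $D$.
By (S1) it agrees with $F$ on this intersection.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sphere}}

Proposition~\ref{prop:across} does not apply at the vertices. So we rotate a cap in such a way that its vertices stay where the immersion is already defined.
Let $\Gamma=\{y\in\Sph:y_2=\cdots=y_n=0\}$, and consider the hemispheres
\[ D^\theta=\{y\in\Sph:\re(e^{-i\theta}y_1)>0\},\qquad\theta\in\R. \]
They are caps whose vertices lie on the circle $\Gamma$. The compact set $\overline{D^0}\cup\Gamma$ is not all of $\Sph$, so an automorphism contracts it into the image of a chart
of $S$. This gives a CR immersion $F_0$ into $S$ of a neighborhood of $\overline{D^0}\cup\Gamma$.

Let $\Theta$ be the set of $\theta$ for which there is a CR immersion $F^\theta$ into $S$ of a neighborhood of $\overline{D^\theta}$ which agrees with $F_0$ near
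$\Gamma\cap\overline{D^\theta}$. This set is open and contains $0$. We show that it is closed.

Let $\theta_j\in\Theta$ converge to $\theta$. For large $j,k$ the set $D^{\theta_j}\cap D^{\theta_k}$ is connected and meets $\Gamma$, so $F^{\theta_j}=F^{\theta_k}$ on it by (S1).
These maps therefore define a CR immersion of $D^\theta$ which agrees with $F_0$ near $\Gamma\cap D^\theta$. It extends to a small round ball about each point of
$\partial D^\theta$, by $F_0$ at the vertices and by Proposition~\ref{prop:across} elsewhere. If two of these balls meet, their intersection is connected and meets $D^\theta$.
So the extensions are compatible, and $\theta\in\Theta$.

Thus $\Theta=\R$. The maps $F^0$ and $F^\pi$ are both defined on a connected neighborhood of the equator $\{\re y_1=0\}$, and they agree near the vertices.
By (S1) they define a CR immersion $F:\Sph\rightarrow S$. Any two points of $\Sph$ lie on a hyperplane section. Any hyperplane section lies in a cap, since a suitable
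automorphism contracts it into $D_0$. So $F$ is injective. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that the Bergman metric of $\Omega$ is K\"{a}hler-Einstein. By Theorem~\ref{thm:HL} the boundary $S$ is spherical, and by Theorems~\ref{thm:inj}
and~\ref{thm:sphere} there is an injective CR immersion $F:\Sph\rightarrow S$. Lemma~\ref{lem:ext}, with $c<-1$, extends it to a proper holomorphic map
$F:\B\rightarrow\Omega$ with finite fibers. As $\Omega$ is irreducible, $F$ is a finite branched covering. It is injective on $\Sph$ and a local diffeomorphism there,
so points of $\Omega$ near $F(\Sph)$ have exactly one preimage. Thus $F$ has degree one. Since $\Omega$ is normal, $F$ is a biholomorphism. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The Remmert reduction $\pi:M\rightarrow\Omega$ is a biholomorphism outside the exceptional set, and $\Omega$ is a normal Stein space with the same boundary as $M$.
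The two spaces have the same square integrable holomorphic $n$-forms, hence the same Bergman metric outside the exceptional set.
This metric is real analytic on the connected manifold $\Omega^\circ$, so it is Einstein on all of $\Omega^\circ$, and $\Omega\cong\B^n$ by Theorem~\ref{thm:main}.
If it is a multiple of a K\"{a}hler metric on $M$, then the pull-back by $\pi$ of the metric of the ball is non-degenerate. So $\pi$ has no fibers of positive dimension,
and it is a biholomorphism.
\end{proof}

\section{Examples}

We indicate where the intersecting poles occur in some familiar cases.

\subsection{Finite quotients}

Let $\Omega=\B/\Gamma$, where $\Gamma\subset\operatorname{U}(n)$ is a non-trivial finite group acting freely on $\Sph$, and let $F$ be the quotient map.
The pull-back of the Bergman kernel is the rational function $\sum_{\gamma\in\Gamma}K_0(\gamma y,z)\det\gamma$, so Section 3 is not needed.
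A hyperplane through $y$ and $\gamma y$ gives two poles which meet. Case (ii) of Proposition~\ref{prop:two} occurs when $\gamma$ is a scalar, and case (i) otherwise.
This recovers the results of~\cite{EbeXiaXu} and~\cite{GanSah} on these quotients.

\subsection{Cones over abelian varieties}

Let $\Gamma$ be a lattice in the group of Heisenberg translations
\[ (\zeta,s)\mapsto\bigl(\zeta+v,\ s+2\langle\zeta,v\rangle+|v|^2+i\tau\bigr),\qquad v\in\C^{n-1},\ \tau\in\R, \]
of the Siegel domain. Adding the cusp to the quotient gives a normal Stein space $\Omega$, a neighborhood of the vertex in a cone over an abelian variety.
The hyperplane $\{s=R^2\}$ is disjoint from its translates with $v=0$. If $v\neq0$, it meets the translate inside the Siegel domain once $R$ is large, because
$2\langle\zeta,v\rangle+|v|^2+i\tau=0$ has a solution with $|\zeta|<R$. The minimal polynomial of such a translation is $(t-1)^3$, so this is case (i).

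\subsection{Negative bundles}

Let $\mathbf{E}\rightarrow N$ be a negative holomorphic bundle over a compact complex manifold of positive dimension, with $c_1(N)+c_1(\mathbf{E})<0$.
By~\cite[\S 5.1]{vanCo} the disk bundles in $\mathbf{E}$ carry complete K\"{a}hler-Einstein metrics. By Corollary~\ref{cor:main} none of these is a multiple of the Bergman metric.

\begin{thebibliography}{99}

\bibitem{Alex} H. Alexander, \emph{Holomorphic mappings from the ball and polydisc}, Math. Ann. \textbf{209} (1974), 249--256.

\bibitem{Cheng} S. Y. Cheng, \emph{Open problems}, Conference on Nonlinear Problems in Geometry (Katata, 1979), Tohoku University, Sendai, 1979.

\bibitem{ChengYau} S. Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"{a}hler metric on non-compact complex manifolds and the regularity of Fefferman's equation},
Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem{EbeXiaXu} P. Ebenfelt, M. Xiao and H. Xu, \emph{On the classification of normal Stein spaces and finite ball quotients with Bergman-Einstein metrics},
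Int. Math. Res. Not. (2022).

\bibitem{Feff} C. Fefferman, \emph{Monge-Amp\`{e}re equations, the Bergman kernel, and geometry of pseudoconvex domains}, Ann. of Math. \textbf{103} (1976), 395--416.

\bibitem{FolKoh} G. B. Folland and J. J. Kohn, \emph{The Neumann problem for the Cauchy-Riemann complex}, Ann. of Math. Studies 75, Princeton University Press, 1972.

\bibitem{Fried} D. Fried, \emph{Closed similarity manifolds}, Comment. Math. Helv. \textbf{55} (1980), 576--582.

\bibitem{FuWong} S. Fu and B. Wong, \emph{On strictly pseudoconvex domains with K\"{a}hler-Einstein Bergman metrics}, Math. Res. Lett. \textbf{4} (1997), 697--703.

\bibitem{GanSah} S. Ganguly and S. Sahi, \emph{On the classification of Stein spaces with Bergman-Einstein metrics}, arXiv:2607.14621.

\bibitem{GanSin} S. Ganguly and S. Sinha, \emph{Bergman-Einstein metrics on two-dimensional Stein spaces}, Michigan Math. J.

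\bibitem{HuaLi} X. Huang and X. Li, \emph{Bergman-Einstein metric on a Stein space with a strongly pseudoconvex boundary}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem{HuaXia1} X. Huang and M. Xiao, \emph{Bergman-Einstein metrics, a generalization of Kerner's theorem and Stein spaces with spherical boundaries},
J. Reine Angew. Math. \textbf{770} (2021), 183--203.

\bibitem{HuaXia2} X. Huang and M. Xiao, \emph{A uniformization theorem for Stein spaces}, Complex Anal. Synerg. \textbf{6} (2020).

\bibitem{KerSte} N. Kerzman and E. M. Stein, \emph{The Szeg\H{o} kernel in terms of Cauchy-Fantappi\`{e} kernels}, Duke Math. J. \textbf{45} (1978), 197--224.

\bibitem{KulPin} R. Kulkarni and U. Pinkall, \emph{A canonical metric for M\"{o}bius structures and its applications}, Math. Z. \textbf{216} (1994), 89--129.

\bibitem{Lig} E. Ligocka, \emph{The H\"{o}lder continuity of the Bergman projection and proper holomorphic mappings}, Studia Math. \textbf{80} (1984), 89--107.

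\bibitem{Nar} R. Narasimhan, \emph{Imbedding of holomorphically complete complex spaces}, Amer. J. Math. \textbf{82} (1960), 917--934.

\bibitem{NemSha} S. Nemirovski and R. Shafikov, \emph{Conjectures of Cheng and Ramadanov}, Russian Math. Surveys \textbf{61} (2006), 780--782.

\bibitem{Rud} W. Rudin, \emph{Function theory in the unit ball of $\C^n$}, Grundlehren Math. Wiss. 241, Springer, 1980.

\bibitem{vanCo} C. van Coevering, \emph{K\"{a}hler-Einstein metrics on strictly pseudoconvex domains}, arXiv:1101.0186.

\end{thebibliography}

\end{document}
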